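\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Del}{Del}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\TV}{TV}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stretch Factor of Delaunay Graphs in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z\subset\R^d$ be a finite set of sites, and join two sites by a segment when their Voronoi cells share a facet. The stretch factor of this Delaunay graph is the largest ratio of graph distance to Euclidean distance. Let $\tau_d$ be its supremum over all $Z$. A classical theorem of Dobkin, Friedman, and Supowit says that $\tau_2$ is finite. Is $\tau_d$ finite when $d\geq3$? We show that it is, and we determine it asymptotically:
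\[
\frac{\pi}{2}\sqrt{d-1}\ \le\ \tau_d\ \le\ \frac{\pi}{2}\sqrt d .
\]
Both bounds also hold for the edge graphs of $d$-polytopes inscribed in a sphere. Up to a factor depending on the body, the upper bound holds for the convex distance function of every $C^2$ convex body with positive curvature. The proof moves the center of an empty ball along a random curve and reduces the expected length of the resulting walk to a sharp inequality for convex functions of two variables.
\end{abstract}

\section{Introduction}

We study shortest paths in Delaunay graphs. Given a finite set $Z\subset\R^d$ and two sites $p,q\in Z$, we wish to travel from $p$ to $q$ along Delaunay edges, covering a distance at most $t\norm{p-q}$. The least $t$ which works for all pairs is the \emph{stretch factor} of the graph. We write $\tau_d$ for its supremum over all finite $Z\subset\R^d$.

In the plane this problem has a long history. Chew \cite{chew} bounded the stretch factor of Delaunay graphs defined by a triangle in place of a disk, and observed that cocircular sites give $\tau_2\ge\pi/2$. Dobkin, Friedman, and Supowit \cite{dfs} proved that $\tau_2\le(1+\sqrt5)\pi/2$. The bound was lowered to $2.42$ by Keil and Gutwin \cite{kg} and to $1.998$ by Xia \cite{xia}, and it is known that $\tau_2>1.593$ \cite{bdlsv,xz}. Bose, Carmi, Collette, and Smid \cite{bccs} showed that the stretch factor stays bounded when the disk is replaced by any planar convex body. See \cite{bs} for a survey.

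The planar proofs use the fact that a chain of disks has a one-dimensional boundary along which the sites are ordered. Nothing like this is available for $d\ge3$, and to our knowledge it has remained open whether $\tau_d$ is finite for any such $d$. We know of two kinds of partial results. First, the edge graph of a simplicial $3$-polytope inscribed in a sphere has stretch factor at most $0.999\pi$, by an adaptation of Xia's planar argument \cite{sphere}. Second, there are results on average. The \emph{Voronoi path} of a curve visits the sites whose cells the curve crosses. For Poisson sites, the expected length of the Voronoi path of a unit segment is $4/\pi$ in the plane \cite{btz} and is asymptotic to $\sqrt{2d/\pi}$ in $\R^d$ \cite{dcd}. Edelsbrunner and Nikitenko \cite{en} showed that the same constants hold for a wide class of Delaunay mosaics after averaging over all positions of the curve. These averages give no bound for a prescribed pair of sites.

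Our first main result answers the question, with the asymptotically sharp constant. We say that $Z$ is in \emph{general position} when no hyperplane contains $d+1$ sites and no sphere contains $d+2$.

\begin{theorem}\label{thm1}
For every $d\ge3$,
\[
\frac{\pi}{2}\sqrt{d-1}\ \le\ \tau_d\ \le\ \frac{\pi}{2}\sqrt d .
\]
The lower bound remains true if the supremum is restricted to sets in general position.
\end{theorem}

In particular $2.221<\tau_3<2.721$, so the stretch factor in space is strictly larger than in the plane.

The upper bound is not special to the ball. We now fix notation. Let $K\subset\R^d$ be a convex body with the origin in its interior, let $p_K(v)\coloneqq\min\{r\ge0:v\in rK\}$, and put $c\coloneqq\frac12p_K^2$. The Voronoi cell of $z\in Z$ is
\[
V(z)\coloneqq\{x\in\R^d:\ c(z-x)\le c(z'-x)\text{ for all }z'\in Z\}.
\]
The graph $\Del_K(Z)$ has an edge $zz'$, of length $\norm{z-z'}$, when some point lies in $V(z)$ and $V(z')$ and in no other cell. Equivalently, some homothet of $K$ has $z,z'$ on its boundary and contains no other site. We write $\dist$ for the shortest path distance in this graph. When $K$ is a ball, $\Del_K(Z)$ is the Delaunay graph. It is contained in every Delaunay triangulation of $Z$, and it is the $1$-skeleton of the triangulation when $Z$ is in general position.

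We assume that there are constants $0<\lambda\le\Lambda$ such that
\begin{equation}\label{eq:pinch}
c-\tfrac{\lambda}{2}\norm{\cdot}^2\qquad\text{and}\qquad\tfrac{\Lambda}{2}\norm{\cdot}^2-c\qquad\text{are convex.}
\end{equation}
This holds whenever $\partial K$ is $C^2$ with positive Gaussian curvature, since $D^2c$ is then continuous, positive definite, and homogeneous of degree zero on $\R^d\setminus\{0\}$. For the unit ball we have $\lambda=\Lambda=1$, so our second main result contains the upper bound of Theorem \ref{thm1}.

\begin{theorem}\label{thm2}
Let $d\ge2$ and let $K$ satisfy \eqref{eq:pinch}. For every finite $Z\subset\R^d$ and all $p,q\in Z$,
\[
\dist(p,q)\ \le\ \frac{\pi}{2}\,\frac{\Lambda}{\lambda}\,\sqrt d\ \norm{p-q}.
\]
\end{theorem}

The proofs have two further consequences. Corollary \ref{cor:route} gives a randomized local routing algorithm which achieves the Euclidean upper bound in expectation. Corollary \ref{cor:poly} gives the bounds of Theorem \ref{thm1} for inscribed polytopes. For $d=3$ this improves the bound $0.999\pi$ of \cite{sphere} to $0.867\pi$.

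Our argument has a parallel in the treatment of the Voronoi nerve by Shelley and Tartakovsky \cite{st}. They prove that the sites in a translate of $K$ span a connected subgraph of the nerve by moving the center of a homothet and recording the cells it meets \cite[Proposition 2.6]{st}. Following \cite{nw}, they also pass from a statement about one center to a global formula by integrating over the center. We integrate the length of a similar walk to make connectivity quantitative. To see what is gained by integrating, let $K$ be the unit ball and consider the convex function
\[
u(x)=\max_{z\in Z}\bigl(\ip{x}{z}-\tfrac12\norm{z}^2\bigr).
\]
Its gradient at $x$ is the site nearest to $x$. The Voronoi path of a curve $x(\theta)$ therefore has length
\begin{equation}\label{eq:idea}
\int\norm{D^2u\,x'}\,d\theta\ \le\ \int\sqrt{\Delta u\ \ip{D^2u\,x'}{x'}}\,d\theta ,
\end{equation}
at least after smoothing. On a single curve we have no control of $\Delta u$. When $x(\theta)$ is Gaussian, however, an integration by parts expresses the mean of $\Delta u$ through first derivatives of $u$, which the two sites $p$ and $q$ already control.

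Averaging over a pencil of curves is familiar from the work of Semmes \cite{semmes}, and the local bounded variation of gradients of convex functions is classical \cite{aa}. Randomly shifted segments were used to find paths with few edges in the Voronoi graph of a lattice in \cite{bd}. The constant $\pi/2$ comes from a particular pencil, for which we prove a sharp inequality in Proposition \ref{prop:plane}.

Theorem \ref{thm2} does not improve on \cite{xia} for the disk, and it does not cover polytopes or $\ell_p$ balls with $p\ne2$. In view of \cite{bccs}, we conjecture that the stretch factor of $\Del_K(Z)$ is bounded independently of $Z$ for every strictly convex $K$.

In Section \ref{sec:prelim} we relate paths in $\Del_K(Z)$ to a convex function, and in Section \ref{sec:2d} we prove the inequality in two variables. We prove Theorem \ref{thm2} in Section \ref{sec:upper} and the lower bound of Theorem \ref{thm1} in Section \ref{sec:lower}.

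\section{Preliminaries}\label{sec:prelim}

Dilating $K$ changes neither $\Del_K(Z)$ nor $\Lambda/\lambda$, so we assume from now on that $\Lambda=1$. By \eqref{eq:pinch}, $c$ is $C^1$, and for all $v,w\in\R^d$,
\begin{equation}\label{eq:strong}
c(w)\ge c(v)+\ip{\nabla c(v)}{w-v}+\tfrac{\lambda}{2}\norm{w-v}^2,\qquad
\norm{\nabla c(v)-\nabla c(w)}\ge\lambda\norm{v-w}.
\end{equation}
Define
\begin{equation}\label{eq:u}
u(x)\coloneqq\max_{z\in Z}\bigl(\tfrac12\norm{x}^2-c(z-x)\bigr).
\end{equation}
Each function in the maximum is convex by \eqref{eq:pinch}. Thus $u$ is convex, and $u(x)\le\frac12\norm{x}^2$ with equality at every site. We call $x$ \emph{regular} if it lies in only one cell $V(z)$. Near such a point $u$ is $C^1$, with
\begin{equation}\label{eq:grad}
\nabla u(x)=x+\nabla c(z-x).
\end{equation}

We call a continuous curve $x:[0,\pi]\to\R^d$ \emph{generic} if $x(\theta)$ is regular for almost every $\theta$ and never lies in three cells. We call $\theta$ regular when $x(\theta)$ is, and we set
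\[
\TV(x)\coloneqq\sup\sum_{i=1}^n\norm{\nabla u(x(t_i))-\nabla u(x(t_{i-1}))},
\]
where the supremum is over all finite sequences $0<t_0<\dots<t_n<\pi$ of regular parameters. The following lemma is a quantitative analogue of the connectivity argument in \cite{st}.

\begin{lemma}\label{lem:walk}
Let $x$ be a generic curve from $p\in Z$ to $q\in Z$. Then $\dist(p,q)\le\TV(x)/\lambda$.
\end{lemma}

\begin{proof}
Put $z_0\coloneqq p$. Given $z_{j-1}\ne q$, let $\theta_j$ be the supremum of the regular $\theta$ with $x(\theta)\in V(z_{j-1})$. Every point close to a site is regular and lies in the cell of that site, so $\theta_1>0$ and $\theta_j<\pi$.

The cells are closed and finite in number. Hence $x(\theta_j)\in V(z_{j-1})$, and for $\theta$ near $\theta_j$ the point $x(\theta)$ lies only in cells which contain $x(\theta_j)$. There are regular $\theta>\theta_j$ arbitrarily close to $\theta_j$, and for these $x(\theta)\notin V(z_{j-1})$. So $x(\theta_j)$ lies in a second cell $V(z_j)$, and by genericity in no third one. Thus $z_{j-1}z_j$ is an edge, and $x(\theta)\in V(z_j)$ for all regular $\theta$ slightly larger than $\theta_j$.

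It follows that the $\theta_j$ increase strictly. Since $\theta_j$ is determined by $z_{j-1}$, no site is repeated, and the process ends at $q$. Choose regular parameters $\theta_j^-<\theta_j<\theta_j^+$ with $x(\theta_j^-)\in V(z_{j-1})$ and $x(\theta_j^+)\in V(z_j)$, and let them tend to $\theta_j$. By \eqref{eq:grad} and \eqref{eq:strong},
\[
\TV(x)\ \ge\ \sum_j\norm{\nabla c(z_j-x(\theta_j))-\nabla c(z_{j-1}-x(\theta_j))}\ \ge\ \lambda\sum_j\norm{z_j-z_{j-1}}.\qedhere
\]
\end{proof}

Let $e$ be the first coordinate vector of $\R^d$. Let $G$ be a centered Gaussian vector in $\R^d$ with covariance $\mathrm{Id}/d$, so that $\E\norm{G}^2=1$.

\begin{lemma}\label{lem:generic}
Let $a,s:[0,\pi]\to\R$ be continuous. Assume that on $(0,\pi)$ they are $C^1$ and $s>0$. Then $x(\theta)\coloneqq a(\theta)e+s(\theta)G$ is almost surely generic.
\end{lemma}

\begin{proof}
By \eqref{eq:strong}, $\nabla c$ is injective. So for $z\ne z'$ the bisector $\{y:c(z-y)=c(z'-y)\}$ is a $C^1$ hypersurface, and it has measure zero. For each $\theta\in(0,\pi)$ the point $x(\theta)$ has a density, so it is almost surely regular. By Fubini's theorem, almost surely almost every $\theta$ is regular.

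For three distinct sites, let $T\coloneqq\{y:c(z_1-y)=c(z_2-y)=c(z_3-y)\}$. Take $y\in T$ and put $v_i\coloneqq z_i-y$. Euler's identity $\ip{\nabla c(v)}{v}=2c(v)$ and \eqref{eq:strong} give
\[
\ip{\nabla c(v_i)}{v_j}<2c(v_j)=\ip{\nabla c(v_j)}{v_j}\qquad(i\ne j).
\]
Hence none of the three vectors $\nabla c(v_j)$ lies on the segment between the other two, so they are affinely independent. This makes $T$ a $C^1$ submanifold of dimension $d-2$. The curve meets $T$ at a parameter in $(0,\pi)$ only if $G$ lies in the image of the $C^1$ map $(\theta,y)\mapsto(y-a(\theta)e)/s(\theta)$ on $(0,\pi)\times T$. The domain has dimension $d-1$, so the image is a null set. The same reasoning applies at an endpoint where $s\neq 0$. At an endpoint where $s=0$ we use the lemma only when $x(\theta)$ is a site, which we take as part of the hypothesis, and a site lies in one cell only.
\end{proof}

\section{A Two-Dimensional Inequality}\label{sec:2d}

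In this section we write points of $\R^2$ as $y=(a,s)$. We call a function $U:\R^2\to\R$ \emph{admissible} if it is convex, even in $s$, and $C^2$ on $\{s>0\}$, and if
\begin{equation}\label{eq:adm}
U(y)\le\tfrac12\norm{y}^2\quad\text{for all }y,\qquad U(\pm1,0)=\tfrac12 .
\end{equation}
Convexity and evenness give $\partial_sU\ge0$ on $\{s>0\}$. For a curve $\gamma=(a,s)$ which lies in $\{s>0\}$ for $0<\theta<\pi$, we define its \emph{cost} by
\begin{equation}\label{eq:cost}
A_U(\gamma)\coloneqq\int_0^\pi\sqrt{\frac{\partial_sU(\gamma)}{s}\ \ip{D^2U(\gamma)\gamma'}{\gamma'}}\ d\theta .
\end{equation}
This is the form that the right side of \eqref{eq:idea} will take after averaging.

We construct curves from $(1,0)$ to $(-1,0)$ whose mean cost is at most $\pi$. Let
\[
g(\theta)\coloneqq\frac{1}{\sin\theta}\int_0^\theta(\pi-2t)\sin t\,dt\qquad(0<\theta<\pi),\qquad g(0)=g(\pi)\coloneqq0 .
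\]
The integrand is odd about $\pi/2$, so $g(\pi-\theta)=g(\theta)$. On $[0,\pi/2]$ we have $2\cos t\le\pi-2t\le\pi\cos t$, and therefore
\begin{equation}\label{eq:gbound}
\sin\theta\le g(\theta)\le\tfrac{\pi}{2}\sin\theta\qquad(0\le\theta\le\pi).
\end{equation}
Differentiating gives
\begin{equation}\label{eq:gode}
g'+g\cot\theta=\pi-2\theta,\qquad g''+g'\cot\theta-\frac{g}{\sin^2\theta}=-2 .
\end{equation}
For $\xi\ge0$, let
\[
n(\theta)\coloneqq(\cos\theta,\sin\theta),\qquad\kappa\coloneqq1+\xi g(\theta),\qquad\gamma_\xi(\theta)\coloneqq n(\theta)/\kappa .
\]
Thus $\gamma_0$ is the upper unit semicircle, and $\gamma_\xi$ moves inward as $\xi$ grows. We associate with $U$ two functions of $(\theta,\xi)$,
\begin{equation}\label{eq:vm}
v\coloneqq\kappa\bigl(U(\gamma_\xi)+\tfrac12\bigr),\qquad m\coloneqq U(\gamma_\xi)+\tfrac12-\ip{\nabla U(\gamma_\xi)}{\gamma_\xi}.
\end{equation}
Primes denote derivatives in $\theta$. The next lemma will justify our integrations by parts.

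\begin{lemma}\label{lem:ends}
There is an absolute constant $C$ such that for admissible $U$, $0<\theta<\pi$, and $\xi\ge0$,
\[
|v-1|\le C(1+\xi)^3\sin^2\theta,\qquad|m|+|v'|\le C(1+\xi)^3\sin\theta .
\]
\end{lemma}

We defer the proof to Appendix \ref{app:ends}.

\begin{proposition}\label{prop:plane}
Every admissible $U$ satisfies $\displaystyle\int_0^\infty A_U(\gamma_\xi)\exp(-\xi)\,d\xi\le\pi$.
\end{proposition}

\begin{proof}
We write $\gamma$ for $\gamma_\xi$ and evaluate all derivatives of $U$ at $\gamma$.

\emph{Step 1: a linear bound for the integrand.} We have $\kappa\gamma'=n'-\kappa'\gamma$ and $m'=-\ip{D^2U\gamma'}{\gamma}$. From \eqref{eq:vm},
\begin{equation}\label{eq:first}
\ip{\nabla U}{n}=v-\kappa m,\qquad\ip{\nabla U}{n'}=v'-\kappa'm .
\end{equation}
Differentiating the second identity and using $n''=-n$ gives
\[
\kappa\ip{D^2U\gamma'}{\gamma'}=v''+v-(\kappa''+\kappa)m .
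\]
Since $(0,1)=n\sin\theta+n'\cos\theta$ and $\kappa s=\sin\theta$, the identities \eqref{eq:first} also give
\[
\frac{\partial_sU}{\kappa s}=v-\kappa m+(v'-\kappa'm)\cot\theta .
\]
The integrand of \eqref{eq:cost} is the geometric mean of these two nonnegative quantities. With $\cL f\coloneqq f''+f'\cot\theta+2f$, we conclude that
\begin{equation}\label{eq:amgm}
2A_U(\gamma_\xi)\le\int_0^\pi(\cL v-m\,\cL\kappa)\,d\theta .
\end{equation}

\emph{Step 2: integration in $\theta$.} Let $B\coloneqq2+1/\sin^2\theta$. Then
\[
\cL v=2+B(v-1)+\bigl(v'+(v-1)\cot\theta\bigr)',
\]
and by Lemma \ref{lem:ends} the expression $v'+(v-1)\cot\theta$ tends to zero at $0$ and at $\pi$. By \eqref{eq:gode}, $\cL\kappa=2+\xi(Bg-2)$. So \eqref{eq:amgm} becomes
\begin{equation}\label{eq:theta}
2A_U(\gamma_\xi)\le2\pi+\int_0^\pi\Bigl[B\,(v-1-\xi gm)+2(\xi-1)m\Bigr]d\theta .
\end{equation}
By Lemma \ref{lem:ends} and \eqref{eq:gbound}, the bracket is bounded in absolute value by a polynomial in $\xi$. We may therefore integrate it in $\xi$ first.

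\emph{Step 3: integration in $\xi$.} Fix $\theta\in(0,\pi)$, and write $\E_\xi f\coloneqq\int_0^\infty f\exp(-\xi)\,d\xi$. Since $\partial_\xi\gamma=-g\gamma/\kappa$,
\[
\partial_\xi v=gm,\qquad\partial_\xi m=\frac{g}{\kappa}\ip{D^2U\gamma}{\gamma}\ge0 .
\]
The second relation and $\E_\xi(\xi-1)=0$ give
\[
\Gamma\coloneqq\E_\xi\bigl[(\xi-1)m\bigr]=\E_\xi\bigl[(\xi-1)(m-m|_{\xi=1})\bigr]\ge0 .
\]
By \eqref{eq:adm}, $v|_{\xi=0}=U(n)+\frac12\le1$. So the first relation and an integration by parts give $\E_\xi v\le1+g\,\E_\xi m$, that is, $\E_\xi(v-1-\xi gm)\le-g\Gamma$. The mean of the bracket in \eqref{eq:theta} is thus at most $(2-Bg)\Gamma$. Finally, \eqref{eq:gbound} gives $Bg\ge2\sin\theta+1/\sin\theta>2$, so this mean is nonpositive for every $\theta$.
\end{proof}

For $U(y)=\norm{y}-\frac12$, every $\gamma_\xi$ has cost exactly $\pi$. This function corresponds to sites which fill a sphere, and it suggests the construction of Section \ref{sec:lower}.

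\section{Proof of Theorem \ref{thm2}}\label{sec:upper}

Translating and dilating $Z$ does not change the stretch factor, and neither does rotating $Z$ and $K$ together. So we may assume that $p=e$ and $q=-e$. With $u$ as in \eqref{eq:u}, let
\[
U(a,s)\coloneqq\E\,u(ae+sG).
\]
This function is convex and even in $s$. It is smooth on $\{s>0\}$, because there it is a Gaussian convolution of a function of at most quadratic growth. We have $U(a,s)\le\frac12\E\norm{ae+sG}^2=\frac12(a^2+s^2)$, and $U(\pm1,0)=u(\pm e)=\frac12$ because $\pm e$ are sites. Thus $U$ is admissible.

For $\xi\ge0$, write $\gamma_\xi=(a,s)$ and let
\[
x_\xi(\theta)\coloneqq a(\theta)e+s(\theta)G .
\]
This is a random curve from the site $p$ to the site $q$, and by Lemma \ref{lem:generic} it is almost surely generic.

\begin{proposition}\label{prop:mean}
For every $\xi\ge0$, $\TV(x_\xi)$ is bounded above by a random variable of mean at most $\sqrt d\,A_U(\gamma_\xi)$.
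\end{proposition}

\begin{proof}
Write $x=x_\xi$ and $\gamma=\gamma_\xi$. Let $G'$ be an independent copy of $G$, and for $j\ge1$ let $u_j(y)\coloneqq\E\,u(y+G'/j)$. The function $u_j$ is smooth and convex, its derivatives grow at most polynomially, and $\nabla u_j\to\nabla u$ at every regular point. Hence
\begin{equation}\label{eq:lsc}
\TV(x)\le\lim_{\eta\downarrow0}\ \liminf_{j\to\infty}\int_\eta^{\pi-\eta}\norm{D^2u_j(x)\,x'}\,d\theta .
\end{equation}
Let $U_j(a,s)\coloneqq\E\,u_j(ae+sG)$. Then $U_j(a,s)=U\bigl(a,\sqrt{s^2+j^{-2}}\,\bigr)$, so $U_j\to U$ in $C^2$ on compact subsets of $\{s>0\}$. Differentiation under the expectation and Gaussian integration by parts give
\[
\E\ip{D^2u_j(x)x'}{x'}=\ip{D^2U_j(\gamma)\gamma'}{\gamma'},\qquad
\partial_sU_j(\gamma)=\E\ip{\nabla u_j(x)}{G}=\frac sd\,\E\,\Delta u_j(x).
\]
A positive semidefinite matrix $H$ satisfies $\norm{Hw}^2\le(\operatorname{tr}H)\ip{Hw}{w}$. With the Cauchy--Schwarz inequality, this yields
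\[
\E\norm{D^2u_j(x)\,x'}\le\sqrt d\ \sqrt{\frac{\partial_sU_j(\gamma)}{s}\ \ip{D^2U_j(\gamma)\gamma'}{\gamma'}} .
\]
The right side converges uniformly on $[\eta,\pi-\eta]$ to $\sqrt d$ times the integrand of \eqref{eq:cost}. By Fatou's lemma in $j$ and monotone convergence in $\eta$, the right side of \eqref{eq:lsc} has mean at most $\sqrt d\,A_U(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Lemma \ref{lem:walk} and Proposition \ref{prop:mean} give $\lambda\dist(p,q)\le\sqrt d\,A_U(\gamma_\xi)$ for every $\xi\ge0$. By Proposition \ref{prop:plane}, $\lambda\dist(p,q)\le\pi\sqrt d$. Since $\Lambda=1$ and $\norm{p-q}=2$, this is the claim.
\end{proof}

The path found in the proof can be followed without knowing $Z$ in advance. For planar Delaunay triangulations, local routing with bounded stretch is due to Bose and Morin \cite{bm}.

\begin{corollary}\label{cor:route}
Let $K$ be the unit ball. There is a randomized rule for moving a message from $p$ to $q$ along Delaunay edges, with expected length at most $\frac{\pi}{2}\sqrt d\,\norm{p-q}$, in which each step depends only on the current site, its neighbors, and $\cO(d)$ real numbers stored in the message.
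\end{corollary}

\begin{proof}
Draw $G$ and an independent $\xi$ with density $\exp(-\xi)$. The message stores $p$, $q$, $G$, $\xi$, and the current parameter $\theta$, and it follows the site nearest to $x_\xi(\theta)$. A cell is determined by its site and the neighbors of that site, so this rule is local. The singularities of $g$ at $0$ and $\pi$ are removable, so $x_\xi$ is real analytic on $[0,\pi]$. When it is generic, it therefore meets each bisecting hyperplane finitely often, and each change of nearest site is along an edge. By \eqref{eq:grad}, $\nabla u$ is the nearest site, so the route has length $\TV(x_\xi)$. Now apply Propositions \ref{prop:mean} and \ref{prop:plane}.
\end{proof}

\section{Proof of the Lower Bound in Theorem \ref{thm1}}\label{sec:lower}

\subsection{Overview}

Let $k\coloneqq d-1\ge2$, and let $S^k\subset\R^d$ be the unit sphere. We call $h(z)\coloneqq\ip{z}{e}$ the \emph{height} of $z$. We write points of $S^k$ as $z=(\cos\phi,\,\omega\sin\phi)$ with $\phi\in[0,\pi]$ and $\omega\in S^{k-1}\subset\R^k$, and we call $\phi=\phi(z)$ the \emph{latitude}.

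We place the sites densely on $S^k$ and travel between the poles $\pm e$. As in Chew's planar example, going around the sphere costs a factor $\pi/2$. On most of the sphere the sites will resemble a cubical lattice whose main diagonal points along the meridian, and this costs a further factor $\sqrt k$. To rule out shortcuts we use a device resembling that of \cite[Section 6]{st}: in a small perturbation of a degenerate configuration, an affine dependence among four sites decides which balls can be empty.

Let $Y\subset S^k$ be finite. We call distinct $z,z'\in Y$ \emph{linked} if both maximize
\begin{equation}\label{eq:psi}
\psi(w)=\ip{y}{w}-\beta\,h(w)^2
\end{equation}
over $w\in Y$, for some $y\in\R^d$ and $\beta\ge0$ which are not both zero. A \emph{chain} is a sequence in $Y$ whose consecutive terms are linked, and its length is the sum of their Euclidean distances. We will prove the following.

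\begin{proposition}\label{prop:chain}
For every $t<\frac{\pi}{2}\sqrt k$ there is a finite $Y\subset S^k$ containing $\pm e$ in which every chain from $e$ to $-e$ has length greater than $2t$.
\end{proposition}

We first describe linked pairs. We call $Y$ \emph{$\rho$-dense} if every point of $S^k$ is within Euclidean distance $\rho$ of $Y$.

\begin{lemma}\label{lem:Q}
Let $Y$ be $\rho$-dense and let $z,z'$ be linked. Then there are $o\in S^k$ and $\alpha\in[0,1]$ such that $z$ and $z'$ minimize $Q(w-o)$ over $w\in Y$, where
\[
Q(v)\coloneqq(1-\alpha)\norm{v}^2+\alpha\,h(v)^2 .
\]
The minimum is at most $\rho^2$, and $|h(z)-h(z')|\le2\rho$.
\end{lemma}

\begin{proof}
Let $o$ maximize \eqref{eq:psi} over $S^k$. Then $y-2\beta h(o)e=\mu o$ for some $\mu\in\R$, and so
\[
0\le\psi(o)-\psi(w)=\tfrac{\mu}{2}\norm{w-o}^2+\beta\,h(w-o)^2\qquad(w\in S^k).
\]
Since $k\ge2$, we may let $w$ approach $o$ along a tangent direction orthogonal to $e$. This shows that $\mu\ge0$. If $\mu=\beta=0$, then $y=0$, which is excluded. Dividing by $\mu/2+\beta$ proves the first claim. The other two follow from $h(v)^2\le Q(v)\le\norm{v}^2$.
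\end{proof}

\subsection{Construction}

Fix $0<\varepsilon<1/(2k)$. For $v\in\R^k$, let
\[
\ell(v)\coloneqq v_1+\dots+v_k,\qquad R(v)\coloneqq\norm{v}^2+\varepsilon\,\ell(v)^2,\qquad\sigma\coloneqq\sqrt{1/k+\varepsilon}.
\]
Then $R(v)=\sigma^2\ell(v)^2+\norm{v^\perp}^2$, where $v^\perp$ is the orthogonal projection of $v$ onto $\ker\ell$. If $e_i$ is a coordinate vector of $\R^k$, then
\begin{equation}\label{eq:exchange}
R(v)-R(v-2e_i)=4(v_i-1)+4\varepsilon(\ell(v)-1)\ge4\varepsilon\qquad\text{when }v_i\ge1\text{ and }\ell(v)\ge2 .
\end{equation}
We fix the constants
\[
C_1\coloneqq\frac{8\sqrt k}{\sin\varepsilon},\qquad C_2\coloneqq2\sqrt k\,C_1,\qquad C_3\coloneqq2C_2+2,\qquad\zeta\coloneqq\frac{\varepsilon}{(C_2+2)^2}.
\]

Take a point $z_*\in S^k$ with coordinates $(\phi_*,\omega_*)$ and $\phi_*\in[\varepsilon,\pi-\varepsilon]$. As local coordinates near $z_*$, use $\phi-\phi_*$ together with $\sin\phi_*$ times the orthogonal projection of $\omega$ onto $\omega_*^\perp$. Their differential at $z_*$ is an isometry. Identifying them with $(\sigma\ell(x),x^\perp)$ for $x\in\R^k$ gives a smooth parametrization $\Psi$ with $\Psi(0)=z_*$. By compactness, there is an $r_0>0$ independent of $z_*$ such that for $\norm{x},\norm{x'}\le r_0$ and $v\in\R^k$,
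\begin{equation}\label{eq:chart}
\begin{gathered}
\phi(\Psi(x))=\phi_*+\sigma\ell(x),\qquad\bigl|\,\norm{D\Psi(x)v}^2-R(v)\bigr|\le\zeta\norm{v}^2,\\
\tfrac12\norm{x-x'}\le\norm{\Psi(x)-\Psi(x')}\le2\norm{x-x'}.
\end{gathered}
\end{equation}
There is also an $r_1>0$ independent of $z_*$ such that the image of $\{\norm{x}<r_0/2\}$ contains every point of $S^k$ within distance $r_1$ of $z_*$.

Next we cut the sphere into pieces which fit inside these charts. Fix an integer $M\ge k/\varepsilon$. For $r>0$ and $j\in\Z$, define the \emph{wall}
\[
W_j\coloneqq\bigl\{\omega\in S^{k-1}:\ \omega_i\in r(j/M+\Z)\text{ for some }i\bigr\}.
\]
The walls are staggered in the following sense.
\begin{itemize}
\item[(W)] A subset of $S^{k-1}$ of diameter less than $r/M$ meets at most $k$ of any $M$ consecutive walls.
\end{itemize}
Indeed, each of its $k$ coordinate projections contains at most one point of $(r/M)\Z$.

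Divide $[\varepsilon,\pi-\varepsilon]$ into $NM$ intervals of equal length $b$, and let $I_1,\dots,I_{NM}$ be their interiors. The hyperplanes defining $W_j$ cut $\R^k$ into open cubes of side $r$. A \emph{brick} is a nonempty set consisting of the points of $S^k$ with $\phi\in I_j$ and with $\omega$ in one of these cubes. We choose first $r$ small and then $N$ large, so that every brick has diameter less than $r_1$ and
\begin{equation}\label{eq:thin}
\sqrt k\,Mb\le r_2\sin\varepsilon,\qquad\text{where }r_2\coloneqq\frac{r}{3M}.
\end{equation}
For each brick we fix a parametrization $\Psi$ centered at one of its points.

Finally, let $\delta>0$. In the rest of the construction $\delta$ is sufficiently small, and the constants in $\cO(\cdot)$ may depend on everything chosen so far but not on $\delta$. Inside each brick, $Y$ consists of the points $\Psi(x)$ with $x\in\delta\Z^k$ and $\norm{x}\le r_0$ which lie in that brick. On the complement of the bricks, $Y$ is any finite subset which contains $\pm e$ and comes within $\delta$ of every point of the complement.

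The set $Y$ is $2\sqrt k\,\delta$-dense. To see this, take a point $\Psi(x)$ of a brick and join $x$ by a segment to a nearest point of $\delta\Z^k$. By \eqref{eq:chart}, the image of the segment has length at most $\sqrt k\,\delta$, and it either ends at a point of $Y$ or meets the complement of the bricks. Lemma \ref{lem:Q} now bounds the height difference of a linked pair by $4\sqrt k\,\delta$. Since $h=\cos\phi$, every linked pair whose interval of latitudes meets $[\varepsilon,\pi-\varepsilon]$ satisfies
\begin{equation}\label{eq:step}
|\phi(z)-\phi(z')|\le C_1\delta .
\end{equation}

\subsection{Chains}

We call $z\in Y$ \emph{deep} if all points of $S^k$ within distance $C_3\delta$ of $z$ lie in one brick.

\begin{lemma}\label{lem:slope}
If $z$ is deep and $z,z'$ are linked, then $\displaystyle\norm{z-z'}\ge\frac{1-\varepsilon}{\sigma}\,|\phi(z)-\phi(z')|$.
\end{lemma}

\begin{proof}
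If $\norm{z-z'}\ge\sqrt k\,C_1\delta$, this follows from \eqref{eq:step} and $1/\sigma\le\sqrt k$. Otherwise $z'$ lies in the brick of $z$. Then $z=\Psi(x)$ and $z'=\Psi(x+\delta v)$ with $x\in\delta\Z^k$ and $0\ne v\in\Z^k$, and \eqref{eq:chart} gives $\norm{v}\le C_2$ and
\[
\norm{z-z'}\ge\delta\sqrt{1-\zeta}-\cO(\delta^2)\ge(1-\varepsilon)\delta,\qquad|\phi(z)-\phi(z')|=\sigma\delta\,|\ell(v)| .
\]
So it suffices to prove that $|\ell(v)|\le1$.

Assume that $\ell(v)\ge2$, and pick $i$ with $v_i\ge1$. The case $\ell(v)\le-2$ is identical with $-e_i$ in place of $e_i$. Let
\[
w\coloneqq\Psi(x+\delta e_i),\qquad w'\coloneqq\Psi(x+\delta v-\delta e_i).
\]
These points are within $C_3\delta$ of $z$, so they belong to $Y$. By Taylor's theorem, \eqref{eq:exchange}, \eqref{eq:chart}, and the choice of $\zeta$,
\[
\norm{z-z'}^2-\norm{w-w'}^2\ge2\varepsilon\delta^2-\cO(\delta^3).
\]
Similarly, since $\ell(v)^2-(\ell(v)-2)^2\ge4$,
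\[
h(z-z')^2-h(w-w')^2\ge4\sigma^2\delta^2\sin^2\varepsilon-\cO(\delta^3).
\]
Let $Q$ and $o$ be given by Lemma \ref{lem:Q}. Taking a convex combination of the last two inequalities, we find a $c_0>0$, independent of $\delta$ and $\alpha$, with
\begin{equation}\label{eq:gap}
Q(z-z')-Q(w-w')\ge c_0\delta^2 .
\end{equation}

The midpoints $\bar z\coloneqq\frac12(z+z')$ and $\bar w\coloneqq\frac12(w+w')$ differ by $\cO(\delta^2)$. By convexity and Lemma \ref{lem:Q}, $Q(\bar z-o)\le4k\delta^2$. As $\sqrt Q$ is a seminorm bounded by $\norm{\cdot}$, it follows that $Q(\bar w-o)\le Q(\bar z-o)+\cO(\delta^3)$. The parallelogram law and \eqref{eq:gap} now give
\begin{align*}
Q(w-o)+Q(w'-o)&=2Q(\bar w-o)+\tfrac12Q(w-w')\\
&\le Q(z-o)+Q(z'-o)-\tfrac12c_0\delta^2+\cO(\delta^3).
\end{align*}
For small $\delta$, this contradicts the fact that $z$ and $z'$ both minimize $Q(\cdot-o)$ over $Y$.
\end{proof}

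\begin{proof}[Proof of Proposition \ref{prop:chain}]
Fix a chain from $e$ to $-e$. Group the intervals $I_j$ into $N$ blocks of $M$ consecutive ones, and consider a block which spans $(\phi_0,\phi_0+Mb)$. Take the first term of the chain with $\phi\ge\phi_0+Mb$ and the last earlier term with $\phi\le\phi_0$. Let $P$ be the part of the chain strictly between these two terms. All latitudes on $P$ lie in $(\phi_0,\phi_0+Mb)$, so the subchains belonging to different blocks are disjoint. By \eqref{eq:step}, $P$ starts and ends within $C_1\delta$ of the two ends of this interval. We claim that $P$ has length at least
\begin{equation}\label{eq:block}
\frac{1-\varepsilon}{\sigma}\,(M-k)\,b-\cO(\delta).
\end{equation}

\emph{The subchain moves far sideways.} Suppose that two terms of $P$ have $\norm{\omega-\omega'}\ge r_2$. Their distance is at least $\sqrt{\sin\phi\sin\phi'}\,\norm{\omega-\omega'}\ge r_2\sin\varepsilon$. By \eqref{eq:thin}, $P$ has length at least $\sqrt k\,Mb$, which proves the claim.

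\emph{The subchain avoids most walls.} Otherwise, the points of $S^{k-1}$ within distance $r_2$ of the $\omega$-coordinates of $P$ form a set of diameter less than $3r_2=r/M$. By (W), this set misses $W_j$ for at least $M-k$ indices $j$ of the block. Fix such a $j$, and let $z$ be a term of $P$ whose latitude lies in $I_j$, more than $2C_3\delta$ from its ends. The spherical cap of Euclidean radius $C_3\delta$ about $z$ is connected, its latitudes lie in $I_j$, and for small $\delta$ its $\omega$-coordinates avoid $W_j$. So $z$ is deep.

By \eqref{eq:step}, every latitude in $I_j$ at distance more than $(C_1+2C_3)\delta$ from the ends is therefore crossed by a step of $P$ which starts at a deep term with latitude in $I_j$. By Lemma \ref{lem:slope}, these steps have total length at least $(1-\varepsilon)b/\sigma-\cO(\delta)$. Different $j$ use different steps, and summing over $j$ proves the claim.

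We now sum \eqref{eq:block} over the blocks. Since $M-k\ge(1-\varepsilon)M$ and $NMb=\pi-2\varepsilon$, the chain has length at least
\[
\frac{(1-\varepsilon)^2(\pi-2\varepsilon)}{\sqrt{1/k+\varepsilon}}-\cO(\delta).
\]
This exceeds $2t$ when first $\varepsilon$ and then $\delta$ are small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The upper bound is Theorem \ref{thm2} for the unit ball. For the lower bound, let $t<\frac{\pi}{2}\sqrt{d-1}$ and take $Y$ from Proposition \ref{prop:chain}. Let $T$ multiply the first coordinate by $1+\eta$. There are finitely many chains without repeated terms, so for small $\eta>0$ the image under $T$ of every chain from $e$ to $-e$ has length greater than $t\norm{Te-T(-e)}$.

Choose sets $Z_n=\{z^{(n)}:z\in Y\}$ in general position with $z^{(n)}\to Tz$. Suppose that $z^{(n)}$ and $z'^{(n)}$ are joined by a Delaunay edge for infinitely many $n$. For these $n$, both maximize $\ip{y_n}{\cdot}-\beta_n\norm{\cdot}^2$ over $Z_n$, for some $y_n$ and $\beta_n>0$ with $\norm{y_n}+\beta_n=1$. Pass to a convergent subsequence of $(y_n,\beta_n)$. Since
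\[
\norm{Tw}^2=1+(2\eta+\eta^2)\,h(w)^2\qquad(w\in S^k),
\]
we find that $z$ and $z'$ both maximize a function of the form \eqref{eq:psi} over $Y$. Thus for large $n$, every Delaunay edge of $Z_n$ comes from a linked pair. All distances converge as $n\to\infty$, so for large $n$ the stretch factor of $Z_n$ is greater than $t$.
\end{proof}

\begin{corollary}\label{cor:poly}
Let $d\ge3$. The edge graph of every $d$-polytope with vertices on a sphere has stretch factor at most $\frac{\pi}{2}\sqrt d$. For every $t<\frac{\pi}{2}\sqrt{d-1}$, there is such a polytope which is simplicial and has stretch factor greater than $t$.
\end{corollary}

\begin{proof}
When $Z\subset S^k$, the sites nearest to $x$ are those which maximize $\ip{x}{\cdot}$. So the Delaunay graph of $Z$ is the edge graph of its convex hull, and Theorem \ref{thm2} gives the first claim. For the second, take $Y$ from Proposition \ref{prop:chain} and approximate it by sets $Z_n\subset S^k$ with no $d+1$ points on a hyperplane. The endpoints of an edge of the convex hull maximize a linear functional of norm one. The limiting argument above, with $\beta=0$, shows that for large $n$ every edge comes from a linked pair.
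\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:ends}}\label{app:ends}

Let $\Phi(y)\coloneqq\frac12\norm{y}^2-U(y)\ge0$. If $w$ is a subgradient of $U$ at $y$, then
\[
U(y)+\ip{w}{w-y}\le U(w)\le\tfrac12\norm{w}^2,
\]
which rearranges to $\norm{y-w}^2\le2\Phi(y)$. At $y_0=(\pm1,0)$ we have $\Phi(y_0)=0$, so $y_0$ is itself the subgradient of $U$ there. The subgradient inequality at $y_0$ reads $\Phi(y)\le\frac12\norm{y-y_0}^2$. Hence on $\{s>0\}$,
\begin{equation}\label{eq:Phi}
0\le\Phi(y)\le\tfrac12\norm{y-y_0}^2,\qquad\norm{\nabla\Phi(y)}\le\norm{y-y_0}.
\end{equation}

Fix $\theta$ and $\xi$, write $\gamma=\gamma_\xi(\theta)$, and let $y_0$ be whichever of $(\pm1,0)$ is closer to $n(\theta)$. By \eqref{eq:gbound},
\[
\norm{\gamma-y_0}\le(\kappa-1)+\norm{n-y_0}\le\tfrac{\pi}{2}(1+\xi)\sin\theta .
\]
Substituting $U=\frac12\norm{\cdot}^2-\Phi$ into \eqref{eq:vm} and \eqref{eq:first}, and using $\norm{\gamma}=1/\kappa$ and $\ip{\gamma}{n'}=0$, we get
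\begin{gather*}
v-1=\frac{(\kappa-1)^2}{2\kappa}-\kappa\,\Phi(\gamma),\qquad
m=\frac{1-\kappa^{-2}}{2}-\Phi(\gamma)+\ip{\nabla\Phi(\gamma)}{\gamma},\\
v'=\kappa'm-\ip{\nabla\Phi(\gamma)}{n'} .
\end{gather*}
By \eqref{eq:gbound} and \eqref{eq:gode}, $0\le\kappa-1\le\frac{\pi}{2}\xi\sin\theta$ and $|\kappa'|\le\frac{3\pi}{2}\xi$. Together with \eqref{eq:Phi}, the first two formulas give $|v-1|\le C(1+\xi)^3\sin^2\theta$ and $|m|\le C(1+\xi)^2\sin\theta$. The third then gives the bound on $v'$. \qed

\end{document}
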